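# Large components of character varieties of Kähler manifolds and fixed points in Higgs bundle moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a compact Kähler manifold and $\mathfrak g$ a simple complex Lie algebra with adjoint group $G$. Consider an irreducible component of the $G$-character variety of $Y$ which contains a Zariski dense representation. We prove that, if its dimension exceeds an explicit constant $N(\mathfrak g)\le 2\dim\mathfrak g$, then it is pulled back from an orbicurve. It is then birational to a component of the fixed point locus of a finite group acting on the character variety of a compact Riemann surface. For $n\ge3$ we have $N(\mathfrak{sl}_n)=n^2-1$, and we construct components of dimension at least $\lfloor (n-2)^2/2\rfloor$ which do not come from curves.

We deduce a structure theorem for all the components of the character varieties of Kähler groups. Our results extend to every rank the factorization theorem for non-rigid local systems of rank two due to Simpson.

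## 1. Introduction

**Background and statement of the problem**

Let $X$ be a compact Riemann surface and $G$ a reductive complex Lie group. Fixed points of finite groups acting on the moduli space of $G$-Higgs bundles over $X$ have been described by Barajas [Ba], building on Narasimhan–Ramanan [NR] and García-Prada–Ramanan [GR]. The answer is given in terms of twisted equivariant Higgs bundles or, when the Higgs field is not rescaled, in terms of representations of orbifold fundamental groups. One reason for the interest in these loci is that they are hyperkähler, so that they may support branes.

There is a much larger supply of hyperkähler subvarieties. Any holomorphic map from $X$ to a compact Kähler manifold $Y$ provides some, by pulling back the representations of $\pi_1(Y)$. When $Y$ is the total space of a family of curves, we obtain in this way fixed points of the monodromy group, which is usually infinite. It is natural to ask how much is gained. *Which varieties occur as components of character varieties of compact Kähler manifolds?*

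In rank one the components are tori, and the loci where $H^1$ jumps are governed by maps to curves, see Beauville [Be] and Green–Lazarsfeld [GL]. In rank two, every non-rigid Zariski dense representation factors projectively through an orbicurve, see Simpson [S1] and Corlette–Simpson [CS]. This fails in higher rank [S4]. What is known for projective $Y$, by Zuo [Zu] and Katzarkov [Ka], is a factorization through a variety whose dimension is at most the rank of $G$. This says nothing when $Y$ is a surface and the rank of $G$ is at least two.

We show that the rank two statement holds for every simple group as soon as the number of moduli exceeds a constant which is independent of $Y$.

**Components with simple monodromy group**

Let $Y$ be a compact connected Kähler manifold with fundamental group $\pi$. Given a reductive group $H$ with identity component $H_0$, set
$$\mathcal R(\pi,H):=\operatorname{Hom}(\pi,H)/\!\!/H_0 .$$
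All varieties carry their reduced structure. A representation $\pi\to H$ is **dense** if the Zariski closure of its image contains $H_0$. A **dense component** of $\mathcal R(\pi,H)$ is the image of an irreducible component of $\operatorname{Hom}(\pi,H)$ which contains a dense representation.

A **fibration** is a holomorphic map $f:Y\to C$ with connected fibres onto a compact Riemann surface. Its multiple fibres make $C$ an orbicurve, and a general fibre $F$ gives an exact sequence (see [Py])
$$\pi_1(F)\to\pi\to\pi_1^{\rm orb}(C)\to1. \tag{1.1}$$

Let $\mathfrak g$ be a simple complex Lie algebra, $G:=\operatorname{Int}(\mathfrak g)$ and $\widehat G:=\operatorname{Aut}(\mathfrak g)$. Normalize the Casimir operator to be the identity on $\mathfrak g$. Let $c$ be the minimum of $2$ and its smallest non-zero eigenvalue on $\operatorname{Sym}^2\mathfrak g$, and set
$$N(\mathfrak g):=\Big(\frac2c-1\Big)\dim\mathfrak g .$$
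The standard decompositions of $\operatorname{Sym}^2\mathfrak g$ give the following values. In all cases $N(\mathfrak g)\le2\dim\mathfrak g$.

| $\mathfrak g$ | $c$ | $N(\mathfrak g)$ |
|---|---|---|
| $\mathfrak{sl}_2$ | $2$ | $0$ |
| $\mathfrak{sl}_n$, $n\ge3$ | $1$ | $n^2-1$ |
| $\mathfrak{sp}_{2n}$, $n\ge2$ | $n/(n+1)$ | $(n+2)(2n+1)$ |
| $\mathfrak{so}_7$ | $6/5$ | $14$ |
| $\mathfrak{so}_n$, $n\ge8$ | $n/(n-2)$ | $(n-1)(n-4)/2$ |
| $G_2,\ F_4,\ E_6,\ E_7,\ E_8$ | $\frac76,\ \frac{13}9,\ \frac32,\ \frac{14}9,\ \frac85$ | $10,\ 20,\ 26,\ 38,\ 62$ |

**Theorem A** (Theorem 4.6). *Let $\mathcal Z$ be a dense component of $\mathcal R(\pi,\widehat G)$ with $\dim\mathcal Z>N(\mathfrak g)$. There is a fibration $f:Y\to C$ onto a hyperbolic orbicurve such that $\mathcal Z$ is the pullback of a dense component of $\mathcal R(\pi_1^{\rm orb}(C),\widehat G)$.*

*Moreover, $C=X/\Gamma$ for a compact Riemann surface $X$ and a finite subgroup $\Gamma$ of $\operatorname{Aut}(X)\times\operatorname{Out}(G)$, and $\mathcal Z$ maps birationally to an irreducible component of the fixed point locus $\mathcal R(\pi_1(X),G)^\Gamma$.*

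For example, a Zariski dense $\mathrm{PGL}(3,\mathbb C)$-local system with more than eight moduli comes from a curve. The threshold for $\mathfrak{sl}_n$ is asymptotically optimal up to a factor of two.

**Theorem B** (Theorem 5.3). *For each $n\ge4$ there is a smooth projective surface $Y$ such that $\mathcal R(\pi,\mathrm{PGL}(n,\mathbb C))$ has a dense component of dimension at least $\lfloor(n-2)^2/2\rfloor$ which is not pulled back by any fibration.*

**Components for a general reductive group**

Allowing the disconnected group $\widehat G$ in Theorem A lets us remove every hypothesis on the monodromy. As in the Prym–Narasimhan–Ramanan construction of [Ba], the answer involves étale covers.

**Theorem C** (Theorem 6.1). *For any connected reductive group $G$, every irreducible component of $\mathcal R(\pi,G)$ is, up to finite surjective morphisms, a product of:*

1. *an algebraic torus;*
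2. *dense components of character varieties of orbicurves, over which finite étale covers of $Y$ fibre;*
3. *a variety of dimension at most $2\dim G$.*

In particular, a Kähler group with property (T) satisfies $\dim\mathcal R(\pi,G)\le2\dim G$, however many generators it needs (Corollary 6.2).

**Fixed points of infinite groups**

Large fixed point loci of monodromy groups reduce to those of finite groups, and so they are described by [Ba].

**Theorem D** (Theorem 7.1). *Let $Y\to B$ be a holomorphic submersion of compact Kähler manifolds whose fibres are curves of genus at least two. Let $X$ be a fibre and $G=\operatorname{Int}(\mathfrak g)$. Consider an irreducible component of $\mathcal R(\pi_1(X),G)^{\pi_1(B)}$ which contains a dense representation and has dimension greater than $N(\mathfrak g)$. Then it is pulled back from a fixed orbicurve, which is dominated by all the fibres.*

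**Method and further developments**

The new ingredient is an inequality, proved in Section 3. The tangent space $T$ to $\mathcal Z$ at a general point determines a class $\beta\in H^2(Y,\operatorname{Sym}^2\mathfrak g)$. The vanishing of the obstruction $[T,T]$ computes the Casimir operator on $\beta$, and the Hodge–Riemann relations give a sign to each of its components. When $T$ is large, these two facts force the cup product $T\times T\to H^2(Y,\mathbb C)$ to take values in an isotropic line.

This cup product was used to study Kähler groups by Reznikov [Re], and the Hodge theory that we need is due to Simpson [S2]. In Section 4 we pass from the isotropic line to a fibration by means of spectral one-forms, following a technique of Simpson and Zuo [S1, S3, Zu].

We do not classify the components below the threshold, and we do not treat non-compact $Y$. We also leave open whether Theorem A has an analogue for arbitrary hyperkähler subvarieties of moduli spaces of Higgs bundles. See Lam [La] for conjectural exotic examples of small dimension.

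## 2. Character varieties of compact Kähler manifolds

Throughout Sections 2, 3 and 4, $\mathfrak g$ is simple, $G=\operatorname{Int}(\mathfrak g)$, and $Y$ has dimension $m$ and Kähler form $\omega$. We assume that $m\ge2$, since for $m=1$ we may take $f=\mathrm{Id}$ in Theorem A.

### 2.1. Dense representations and fixed points

Density is a Zariski open condition on $\operatorname{Hom}(\pi,\widehat G)$, by [AB] applied to the kernel of $\pi\to\widehat G/G$. It is inherited by the restrictions to subgroups of finite index and to the commutator subgroup. Dense representations have trivial centralizer in $\widehat G$ and are stable in the sense of GIT, hence $\widehat G$ acts on them freely and properly.

**Lemma 2.1.** *Let $\rho:\pi\to\widehat G$ be dense and let $\Pi$ be a normal subgroup of $\pi$. Then either $\rho(\Pi)=1$, or the restriction $H^1(\pi,\mathfrak g)\to H^1(\Pi,\mathfrak g)$ is injective.*

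*Proof.* The Zariski closure of $\rho(\Pi)$ is normalized by the simple group $G$. If it meets $G$ trivially then it commutes with $G$, so it is trivial. Otherwise it contains $G$. Then $\mathfrak g^\Pi=0$, and we use the inflation–restriction sequence. ∎

Assume now that $\Pi$ is a finitely generated normal subgroup of a finitely generated group $\pi$. Set $\Gamma:=\pi/\Pi$ and fix a homomorphism $\nu:\Gamma\to\operatorname{Out}(G)=\widehat G/G$. The group $\Gamma$ acts on $\mathcal R(\Pi,G)$: an element $\gamma\in\pi$ sends the class of $\sigma$ to the class of $\delta\mapsto g^{-1}\sigma(\gamma\delta\gamma^{-1})g$, where $g\in\widehat G$ lifts $\nu(\gamma)$.

**Lemma 2.2.** *Consider the open subset of $\mathcal R(\pi,\widehat G)$ given by the representations which lift $\nu$ and are dense on $\Pi$. Restriction maps it homeomorphically onto the set of dense points of $\mathcal R(\Pi,G)^\Gamma$. In particular, it matches their irreducible components birationally.*

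*Proof.* Let $\sigma$ be dense with $\Gamma$-fixed class. For each $\gamma\in\pi$ there is a unique lift $\rho(\gamma)$ of $\nu(\gamma)$ such that $\sigma(\gamma\delta\gamma^{-1})=\rho(\gamma)\sigma(\delta)\rho(\gamma)^{-1}$ for all $\delta\in\Pi$. By uniqueness, $\rho$ is a homomorphism and it is the only extension of $\sigma$. It depends continuously on $\sigma$ because the action of $\widehat G$ is proper. ∎

### 2.2. Non-abelian Hodge theory

Let $\rho:\pi\to\widehat G$ be dense, let $(V,D)$ be the associated flat bundle with fibre $\mathfrak g$, and let $\kappa$ be the negative of the Killing form. By Corlette [Co], $V$ has a harmonic metric $\kappa(\cdot,\tau\,\cdot)$, where $\tau$ is a compact conjugation on each fibre. We extend $\tau$ to forms by complex conjugation. Then
$$D=D'+D'',\qquad D'=\partial+\varphi^*,\qquad D''=\bar\partial+\varphi .$$
Here the connection $\partial+\bar\partial$ commutes with $\tau$, and the Higgs field $\varphi\in\Omega^{1,0}(V)$ and $\varphi^*=-\tau\varphi$ act by the bracket. We have $\bar\partial\varphi=0$, $[\varphi,\varphi]=0$ and $(D'')^2=0$.

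These structures extend to the tensor powers of $V$, including the trivial bundle. By [S2, §2], the Laplacians satisfy $\Delta_D=2\Delta_{D'}=2\Delta_{D''}$, and they commute with the contraction $\Lambda$ by $\omega$.

Define an antilinear operator on forms by
$$J:=\mathsf W\circ\tau,\qquad \mathsf W=i^{\,q-p}\ \text{ on forms of type }(p,q).$$
It preserves norms and commutes with wedge products, brackets and $\kappa$. It satisfies $J^2=(-1)^k$ on $k$-forms, and $JD''J^{-1}=-iD'$. Thus $J$ commutes with the Laplacian and with the harmonic projection. It therefore acts on cohomology, and it does so compatibly with cup products.

Given a tensor power $W$ of $V$, we have a symmetric bilinear form
$$\langle x,y\rangle:=\int_Y\kappa(x\wedge y)\wedge\omega^{m-2},\qquad x,y\in H^2(Y,W).$$
Let $L:=\{x\in H^2(Y,\mathbb C)\mid Jx=x\}$. This is a real form of $H^2(Y,\mathbb C)$ which does not depend on $\rho$, and it contains the real classes of type $(1,1)$.

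**Lemma 2.3.**

1. *Let $W'\subset W$ be a flat $\tau$-invariant sub-bundle with $H^0(Y,W')=0$. Then $\langle x,Jx\rangle\le0$ for all $x\in H^2(Y,W')$.*
2. *If $0\ne x\in H^2(Y,\mathbb C)$ and $\langle x,\omega\rangle=0$, then $\langle x,Jx\rangle<0$. In particular, $L$ has signature $(1,b_2(Y)-1)$.*
3. *The form $h(a,b):=\langle\kappa(a\cup Jb),\omega\rangle$ on $H^1(Y,V)$ is a positive multiple of the $L^2$-product of harmonic representatives. The class $e(a):=\kappa(a\cup Ja)$ lies in the convex cone*
$$L^+:=\{x\in L\mid\langle x,x\rangle\ge0,\ \langle x,\omega\rangle\ge0\}.$$

*Proof.* For a one-form $a$ and a primitive two-form $x$, the pointwise Hodge–Riemann relations read
$$\begin{aligned}\kappa(a\wedge Ja)\wedge\omega^{m-1}&=(m-1)!\,|a|^2\,\mathrm{vol},\\ \kappa(x\wedge Jx)\wedge\omega^{m-2}&=-(m-2)!\,|x|^2\,\mathrm{vol}.\end{aligned} \tag{2.1}$$
If $x$ is harmonic then $\Lambda x$ is a flat section, which vanishes under the hypotheses of (1) or (2). This proves (1), (2) and the first claim of (3).

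By (2.1), at each point of $Y$ the $J$-invariant scalar two-forms constitute a Lorentzian space for the product $x\wedge y\wedge\omega^{m-2}/\mathrm{vol}$. Let $\alpha_k$ be the components of $a$ in a $\tau$-fixed orthonormal basis of the fibre of $V$. Then
$$\kappa(a\wedge Ja)=\sum_k\alpha_k\wedge J\alpha_k. \tag{2.2}$$
Each summand is $J$-invariant, has square zero and pairs non-negatively with $\omega$. So the sum lies in the closed positive cone at each point, and we integrate. ∎

### 2.3. Tangent spaces

Let $\widetilde{\mathcal Z}\subset\operatorname{Hom}(\pi,\widehat G)$ be an irreducible component with image a dense component $\mathcal Z$. Let $U\subset\widetilde{\mathcal Z}$ be the set of dense representations at which the reduced variety $\operatorname{Hom}(\pi,\widehat G)$ is smooth. This is a connected complex manifold, which is Zariski dense in $\widetilde{\mathcal Z}$ and open in $\operatorname{Hom}(\pi,\widehat G)$.

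For $\rho\in U$, let $T_\rho\subset H^1(Y,V)$ be the image of the tangent space to $U$. Since $G$ acts freely on $U$, we have $\dim T_\rho=\dim\mathcal Z$.

**Lemma 2.4.** *We have $T_\rho=\{a\in H^1(Y,V)\mid[a,a]=0\in H^2(Y,V)\}$. Hence $[T_\rho,T_\rho]=0$ and $JT_\rho=T_\rho$.*

*Proof.* By the theorem of Goldman–Millson and Simpson ([GM], [S2, §2]), the germ of $\operatorname{Hom}(\pi,\widehat G)$ at a reductive representation is isomorphic to the germ at $0$ of the cone $Q$ of cocycles whose class $a$ satisfies $[a,a]=0$. In our case the reduced cone $Q$ is smooth, so it is a linear space of dimension $\dim U$. It contains the tangent space to $U$, whose elements are unobstructed. Thus the two are equal.

The remaining claims hold because the bracket is symmetric on $H^1$ and commutes with $J$. ∎

## 3. The Casimir inequality

Fix a dense representation $\rho$ and a $J$-invariant subspace $T\subset H^1(Y,V)$ of dimension $d>0$, such that $[T,T]=0$. Choose an $h$-orthonormal basis $a_1,\dots,a_d$ of $T$ and set
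$$\beta:=\sum_ia_i\cup Ja_i\in H^2(Y,V\otimes V),\qquad s:=\kappa(\beta)=\sum_ie(a_i)\in L^+ .$$
Note that $\langle s,\omega\rangle=d$.

Since $J$ is antilinear, $\beta$ does not depend on the orthonormal basis. Using the basis $(Ja_i)$ we get $\beta=-\sum_iJa_i\cup a_i$. The right hand side is equal both to $J\beta$ and to the image of $\beta$ under the exchange of the factors of $V\otimes V$. Therefore
$$J\beta=\beta\quad\text{and}\quad\beta\in H^2(Y,\operatorname{Sym}^2V).$$

**Lemma 3.1.** *We have $\langle\beta,\beta\rangle\ge-\langle s,s\rangle/d$.*

*Proof.* Set $x_{ik}:=\kappa(a_i\cup a_k)\in H^2(Y,\mathbb C)$. Exchanging the two middle one-forms in $a_i\wedge Ja_i\wedge a_k\wedge Ja_k$ gives
$$\langle\beta,\beta\rangle=-\sum_{i,k}\langle x_{ik},Jx_{ik}\rangle .$$
The numbers $\sigma_{ik}:=\langle x_{ik},\omega\rangle=-h(a_i,Ja_k)$ are antisymmetric in $i,k$, so that $Ja_i=\sum_k\bar\sigma_{ik}a_k$. Hence
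$$\sum_{i,k}|\sigma_{ik}|^2=d\quad\text{and}\quad\sum_{i,k}\bar\sigma_{ik}x_{ik}=s=Js .$$
The classes $y_{ik}:=x_{ik}-\sigma_{ik}s/d$ are orthogonal to $\omega$. By Lemma 2.3 (2),
$$0\ge\sum_{i,k}\langle y_{ik},Jy_{ik}\rangle=\sum_{i,k}\langle x_{ik},Jx_{ik}\rangle-\frac{\langle s,s\rangle}d ,$$
as required. ∎

Let $(u_l)$ be a $\kappa$-orthonormal basis of $\mathfrak g$. The Casimir operator $\mathcal C=-\sum_lu_l^2$ is the identity on $\mathfrak g$. On $\mathfrak g\otimes\mathfrak g$ it is equal to $2-2\Omega$, where $\Omega:=\sum_l\operatorname{ad}u_l\otimes\operatorname{ad}u_l$. It commutes with $\widehat G$ and with $\tau$, so it acts on $V\otimes V$ with flat $\tau$-invariant eigenbundles.

**Lemma 3.2.** *We have $\langle\mathcal C\beta,\beta\rangle=2\langle\beta,\beta\rangle$.*

*Proof.* For $v,v',w,w'\in\mathfrak g$, the invariance of $\kappa$ gives
$$\kappa\big(\Omega(v\otimes v'),w\otimes w'\big)=\sum_l\kappa(u_l,[v,w])\,\kappa(u_l,[v',w'])=\kappa\big([v,w],[v',w']\big).$$
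Thus
$$\langle\Omega\beta,\beta\rangle=-\sum_{i,k}\big\langle[a_i,a_k],[Ja_i,Ja_k]\big\rangle,$$
which vanishes because $[T,T]=0$. ∎

**Proposition 3.3.** *If $d>N(\mathfrak g)$, there is a class $\eta\in L$ with $\langle\eta,\eta\rangle=0$ and $\langle\eta,\omega\rangle=1$, such that $\kappa(a\cup b)\in\mathbb C\eta$ for all $a,b\in T$.*

*Proof.* Decompose $\beta=\beta_0+\sum_{\lambda\ne0}\beta_\lambda$ according to the eigenvalues of $\mathcal C$ on $\operatorname{Sym}^2V$. The summands are mutually orthogonal and fixed by $J$.

Since $\mathfrak g$ is simple, the kernel of $\mathcal C$ is spanned by $\sum_lu_l\otimes u_l$. Hence
$$\beta_0=\frac{s}{\dim\mathfrak g}\otimes\sum_lu_l\otimes u_l,\qquad\langle\beta_0,\beta_0\rangle=\frac{\langle s,s\rangle}{\dim\mathfrak g}.$$
Since $\rho$ is dense, the other eigenbundles have no flat sections. By Lemma 2.3 (1) we have $\langle\beta_\lambda,\beta_\lambda\rangle\le0$ for $\lambda\neq0$. These eigenvalues satisfy $\lambda\ge c$, so Lemma 3.2 yields
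$$2\langle\beta,\beta\rangle=\sum_{\lambda\ne0}\lambda\langle\beta_\lambda,\beta_\lambda\rangle\le c\Big(\langle\beta,\beta\rangle-\frac{\langle s,s\rangle}{\dim\mathfrak g}\Big).$$
Using $c\le2$ and Lemma 3.1, we obtain
$$\frac{c\,\langle s,s\rangle}{\dim\mathfrak g}\le-(2-c)\langle\beta,\beta\rangle\le\frac{(2-c)\langle s,s\rangle}d. \tag{3.1}$$
The hypothesis $d>N(\mathfrak g)$ says that $c/\dim\mathfrak g>(2-c)/d$. As $\langle s,s\rangle\ge0$, it follows from (3.1) that $\langle s,s\rangle=0$.

Set $\eta:=s/d$. Every unit vector $a\in T$ belongs to an orthonormal basis, so both $e(a)$ and $s-e(a)$ lie in $L^+$. An isotropic ray of a Lorentzian cone is extremal, hence $e(a)\in\mathbb R\eta$. By polarization, $\kappa(a\cup Jb)\in\mathbb C\eta$ for all $a,b\in T$. ∎

## 4. Construction of the fibration

Throughout this section we keep the notation of Section 2.3, and we assume that $\dim\mathcal Z>N(\mathfrak g)$. By Lemma 2.4, Proposition 3.3 applies to $T_\rho$ for each $\rho\in U$. It provides a class $\eta_\rho$, which is the unique element of the line $\kappa(T_\rho\cup T_\rho)$ with $\langle\eta_\rho,\omega\rangle=1$.

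### 4.1. The isotropic class

**Lemma 4.1.** *The class $\eta=\eta_\rho$ is independent of $\rho\in U$, and it has type $(1,1)$.*

*Proof.* Two local holomorphic vector fields on $U$ give cocycles $z,z':\pi\to\mathfrak g$ depending holomorphically on $\rho$. Their cup product is the image in $H^2(Y,\mathbb C)$ of the 2-cocycle $(\gamma,\gamma')\mapsto\kappa(z(\gamma),\rho(\gamma)z'(\gamma'))$, so it also depends holomorphically on $\rho$. Thus $\rho\mapsto\eta_\rho$ is holomorphic. It takes values in the real form $L$, hence it is constant.

For $t\in\mathbb C$ with $|t|=1$, the connection $\partial+\bar\partial+t\varphi+\bar t\varphi^*$ is flat and has the same harmonic metric. Its monodromy $\rho_t$ lies in $U$ if $t$ is close to $1$.

Let $R_t$ be multiplication by $t^p$ on forms of type $(p,q)$. This operator is unitary and multiplicative, and it conjugates $\bar\partial+\varphi$ to $\bar\partial+t\varphi$. So it intertwines the harmonic projections of $\rho$ and $\rho_t$, and hence their cup products. By Lemma 2.4 it maps $T_\rho$ to $T_{\rho_t}$. Therefore $R_t\eta\in\mathbb C\eta$, which means that $\eta$ has pure type. This type is $(1,1)$ because $\langle\eta,\omega\rangle\ne0$. ∎

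From now on we represent the elements of $T_\rho$ by harmonic forms. For $y\in Y$, let $P_y$ be the span of the scalar components of the forms $a^{1,0}(y)$, where $a\in T_\rho$. It is a subspace of the holomorphic cotangent space at $y$. Since $JT_\rho=T_\rho$, the components of $a^{0,1}(y)$ lie in $\overline{P_y}$.

**Lemma 4.2.** *We have $\dim P_y\le1$ for every $y\in Y$.*

*Proof.* The forms $a$ and $Ja$ are closed for $D'$ and $D''$, so $\kappa(a\wedge Ja)$ is closed for $\partial$ and $\bar\partial$. Its $(1,1)$-part $\varepsilon(a)$ is then closed, and it represents a multiple of $\eta$ by Lemma 4.1. Writing $\alpha_k=\xi_k+\bar\zeta_k$ in (2.2), with $\xi_k,\zeta_k$ of type $(1,0)$, we get
$$\varepsilon(a)=i\sum_k\big(\xi_k\wedge\bar\xi_k+\zeta_k\wedge\bar\zeta_k\big).$$
For $a,a'\in T_\rho$, the form $\varepsilon(a)\wedge\varepsilon(a')\wedge\omega^{m-2}$ has integral zero, because $\langle\eta,\eta\rangle=0$. It is a sum of non-negative terms, among which are positive multiples of $|\xi_k\wedge\xi'_l|^2\,\mathrm{vol}$. So all the $\xi_k\wedge\xi'_l$ vanish. ∎

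### 4.2. The spectral one-form

The endomorphisms $\operatorname{ad}\varphi(v)$, for $v\in T^{1,0}_yY$, commute with each other. Their joint eigenvalues are linear forms in $v$, which we call the eigenvalues of $\varphi$ at $y$.

**Lemma 4.3.** *For every $\rho\in U$, the eigenvalues of $\varphi$ at $y$ lie in $P_y$. For some $\rho\in U$ they are not identically zero.*

*Proof.* Since $D''\varphi=0$, we may write $\varphi=b+D''u$ with $b$ harmonic and $u\in\Omega^0(V)$. As $[\varphi,\varphi]=0$, the form $[b,b]$ is $D''$-exact, so its harmonic part vanishes. By Lemma 2.4, $b\in T_\rho$.

Taking $(1,0)$-parts, we have $\varphi=b^{1,0}+[\varphi,u]$. If $v$ is annihilated by $P_y$, then $\varphi(v)=[\varphi(v),u(y)]$. Thus the positive powers of $\operatorname{ad}\varphi(v)$ have trace zero, and every eigenvalue vanishes on $v$. This proves the first claim.

By [S2, Lemma 2.7], a bound on the eigenvalues of the Higgs field of a harmonic bundle gives a bound on its pointwise norm, depending only on $Y$ and the rank. Suppose that the eigenvalues vanish for all $\rho\in U$. Then the equivariant harmonic maps are uniformly Lipschitz, so every $\rho\in U$ is $G$-conjugate into a fixed compact subset of $\operatorname{Hom}(\pi,\widehat G)$. The image of $U$ in the affine variety $\mathcal Z$ is then bounded. This is impossible, since it is dense and $\dim\mathcal Z>0$. ∎

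We use the following Lefschetz theorem of Simpson [S3, Theorem 1].

> *Let $\alpha\ne0$ be a holomorphic one-form on a compact connected Kähler manifold. Then either $\alpha$ is the pullback of a one-form by a holomorphic map to a compact Riemann surface, or the level sets of a primitive of $\alpha$ on the universal cover are connected.*

The theorem is stated in [S3] for projective manifolds. For the Kähler case see [Ro, Theorem 4.1] and [Zh].

**Proposition 4.4.** *There is a fibration $f:Y\to C$ whose general fibre $F$ satisfies $\langle\eta,[F]\rangle=0$.*

*Proof.* Fix $\rho\in U$ as in the second claim of Lemma 4.3. The eigenvalues of $\varphi$ form an analytic subset of $T^*Y$ which is finite over $Y$. Choose an irreducible component which dominates $Y$ and is not the zero section, and let $Y'$ be a resolution of it by blow-ups. Then $Y'$ is compact Kähler and the projection $p:Y'\to Y$ is generically finite. The tautological form gives a holomorphic one-form $\alpha\ne0$ on $Y'$.

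By Lemmas 4.2 and 4.3, outside a proper analytic subset of $Y$ each local branch of $\alpha$ spans $P_y$. Hence, by continuity,
$$p^*a\wedge\alpha\wedge\bar\alpha=0\quad\text{for every }a\in T_\rho. \tag{4.1}$$

We claim that $\alpha$ is pulled back from a curve. Otherwise, choose a non-empty level set $\Sigma$ of a primitive of $\alpha$ on the universal cover $\widetilde{Y}'$ which contains no critical point. It is connected, and it is preserved by the commutator subgroup $\Pi$ of $\pi_1(Y')$. Take $0\ne a\in T_\rho$. Its pullback to $\widetilde Y'$ is the differential of a map $\Phi:\widetilde Y'\to\mathfrak g$ satisfying
$$\Phi(\gamma x)=\rho(p_*\gamma)\Phi(x)+z(\gamma),$$
where $z$ is a cocycle representing $p^*a$. By (4.1), $\Phi$ is constant on $\Sigma$, so $z|_\Pi$ is a coboundary.

On the other hand, $p_*\pi_1(Y')$ has finite index in $\pi$. Therefore $p^*a\neq0$ in cohomology, and $\rho\circ p_*$ is dense on both $\pi_1(Y')$ and $\Pi$. This contradicts Lemma 2.1 and proves the claim.

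By the claim there is a non-constant meromorphic function $w'$ on $Y'$ with $dw'\wedge\alpha=0$. At least one of the elementary symmetric functions of its values on the fibres of $p$ is non-constant. This is a meromorphic function $w$ on $Y$, and $dw$ spans $P_y$ outside a proper analytic subset.

Let $F_1$ and $F_2$ be the closures of two general fibres of $w$. They are linearly equivalent divisors with no common component. Every $a\in T_\rho$ pulls back to zero on their smooth loci, and so does $\kappa(a\wedge Ja)$. Hence $\eta$ is orthogonal to the class of each of their components.

In a Lorentzian space, the orthogonal complement of a non-zero isotropic vector is negative semidefinite. Thus $\langle[F_1],[F_2]\rangle\le0$. But this number is the integral of $\omega^{m-2}$ over the effective cycle $F_1\cdot F_2$. So $F_1\cap F_2=\emptyset$, and $w$ is a holomorphic map to $\mathbb P^1$. We take $f$ to be its Stein factorization. ∎

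### 4.3. The factorization theorem

**Proposition 4.5.** *Every $\rho\in U$ factors through $\pi_1^{\rm orb}(C)$.*

*Proof.* Take $0\ne a\in T_\rho$. By Lemma 4.1 and Proposition 4.4,
$$\int_F\kappa(a\wedge Ja)\wedge\omega^{m-2}=\langle e(a),[F]\rangle=0 .$$
By the first equation of (2.1) applied to $F$, we get $a|_F=0$. Let $\Pi$ be the image of $\pi_1(F)$ in $\pi$, which is normal by (1.1). Since $H^1(\Pi,\mathfrak g)$ injects into $H^1(F,V)$, the class $a$ restricts to zero on $\Pi$. Lemma 2.1 gives $\rho(\Pi)=1$. ∎

**Theorem 4.6.** *Let $\mathcal Z$ be a dense component of $\mathcal R(\pi,\widehat G)$ with $\dim\mathcal Z>N(\mathfrak g)$.*

1. *There is a fibration $f:Y\to C$ onto a hyperbolic orbicurve such that $\mathcal Z$ is the pullback of a dense component of $\mathcal R(\pi_1^{\rm orb}(C),\widehat G)$.*
2. *We have $C=X/\Gamma$ for a compact Riemann surface $X$ and a finite subgroup $\Gamma$ of $\operatorname{Aut}(X)\times\operatorname{Out}(G)$, and $\mathcal Z$ maps birationally to an irreducible component of $\mathcal R(\pi_1(X),G)^\Gamma$.*

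*Proof.* By Proposition 4.5, the closed subvariety $\operatorname{Hom}(\pi_1^{\rm orb}(C),\widehat G)$ of $\operatorname{Hom}(\pi,\widehat G)$ contains $U$. So it contains $\widetilde{\mathcal Z}$, necessarily as an irreducible component. The group $\pi_1^{\rm orb}(C)$ has a dense representation, hence it is not virtually abelian and $C$ is hyperbolic. This proves (1).

The induced homomorphism $\nu:\pi_1^{\rm orb}(C)\to\operatorname{Out}(G)$ is constant on $\widetilde{\mathcal Z}$. Choose a torsion-free normal subgroup of finite index contained in $\ker\nu$. It is the fundamental group of a compact Riemann surface $X$, and (2) follows from Lemma 2.2. ∎

## 5. Components which do not come from curves

Our examples come from an explicit flat connection in two variables. Its restriction to a line is a system of the kind produced by middle convolution, see Dettweiler–Reiter [DR] and, for several variables, Haraoka [Ha]. The idea of obtaining such families from integral transforms goes back to Simpson [S4].

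### 5.1. A family of flat connections

Fix $n\ge4$, set $r:=\lfloor n/2\rfloor$ and choose distinct $t_1,\dots,t_n\in\mathbb C$. Let $S^\circ$ be the complement in $\mathbb P^1\times\mathbb P^1$ of the diagonal and the lines $x=t_i$, $y=t_i$. It is an affine surface. Blowing up the points $(t_i,t_i)$ gives a compactification $S$ whose boundary has normal crossings.

Let $E_i$ be the $i$-th diagonal matrix unit. Given an $n\times n$ matrix $A$ with $A^2=1$, set
$$\Theta_A:=\sum_iE_iA\,\frac{dx}{x-t_i}+\sum_iAE_i\,\frac{dy}{y-t_i}-A\,\frac{dx-dy}{x-y}.$$
This form is closed and has no poles along $x=\infty$ or $y=\infty$. Write $P:=\sum_iE_i/(x-t_i)$ and $Q:=\sum_iE_i/(y-t_i)$. The coefficient of $dx\wedge dy$ in $\Theta_A\wedge\Theta_A$ is
$$PQ-APQA+\frac{(P-Q)-A(P-Q)A}{x-y},$$
which vanishes because $P-Q=-(x-y)PQ$. So the connection $d-\epsilon\Theta_A$ is flat for every $\epsilon\in\mathbb C$.

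Choose a rational matrix $A_0$ conjugate to $\operatorname{diag}(I_r,-I_{n-r})$, with no zero entry and no diagonal entry equal to $\pm1$. Let $\mathcal A$ be an irreducible component through $A_0$ of the variety of conjugates of $A_0$ with the same diagonal as $A_0$. Since the trace is fixed,
$$\dim\mathcal A\ge2r(n-r)-(n-1).$$
Fix a sufficiently small rational number $\epsilon>0$. For $A\in\mathcal A$, let $\rho_A:\pi_1(S^\circ)\to\mathrm{PGL}(n,\mathbb C)$ be the projective monodromy of $d-\epsilon\Theta_A$.

**Lemma 5.1.** *The local monodromy of $\rho_A$ around each boundary component of $S$ is non-trivial and has finite order, independent of $A$.*

*Proof.* The residues of $\Theta_A$ are $E_iA$, $AE_i$, $-A$ and, on the exceptional curves,
$$E_iA+AE_i-A=E_iAE_i-(1-E_i)A(1-E_i).$$
The first two have rank one and trace $A_{ii}\ne0$.

Delete the $i$-th row and column of $A$. The eigenvectors of $A$ whose $i$-th coordinate vanishes give at least $r-1$ independent eigenvectors of the resulting matrix with eigenvalue $1$, and at least $n-r-1$ with eigenvalue $-1$. Comparing traces, the remaining eigenvalue is $-A_{ii}\ne\pm1$.

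Thus every residue $R$ is diagonalizable and non-scalar, with rational eigenvalues independent of $A$. For small $\epsilon$ there are no resonances, and the local monodromy is conjugate to $\exp(2\pi i\epsilon R)$. ∎

**Lemma 5.2.** *The representation $\rho_{A_0}$ is dense. The conjugates of the representations $\rho_A$, for $A$ near $A_0$, form a set of dimension at least $n^2-1+\lfloor(n-2)^2/2\rfloor$.*

*Proof.* Restrict to a general line $y=y_0$. We get a Fuchsian system with residues $R_j=\epsilon E_jA$ at $t_j$ and $-\sum_jR_j$ at $y_0$. For arbitrary residues, the monodromy matrices $M_j=1+2\pi iR_j+O(|R|^2)$ depend holomorphically and equivariantly on $(R_1,\dots,R_n)$. This gives a local biholomorphism at $0$.

The tuple $(gE_jAg^{-1})_j$ determines the lines spanned by the columns of $g$. So it determines $g$ up to a diagonal matrix, and then it determines $A$. These tuples therefore form a set of dimension at least
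$$\dim\mathcal A+n^2-n\ge n^2-1+2(r-1)(n-r-1)=n^2-1+\lfloor(n-2)^2/2\rfloor .$$
The determinants of the $M_j$ are constant, so passing to $\mathrm{PGL}(n,\mathbb C)$ does not change the dimension.

Now let $\mathfrak l$ be the Lie algebra generated by the matrices $E_jA_0$. It contains the rank one idempotent $q:=E_1A_0/(A_0)_{11}$. Decomposing under $\operatorname{ad}q$, we see that it contains $(1-q)E_jA_0q$ and $qE_jA_0(1-q)$. Since $A_0$ is invertible and has no zero entry, these span $\operatorname{Hom}(\operatorname{im}q,\ker q)$ and $\operatorname{Hom}(\ker q,\operatorname{im}q)$. Thus $\mathfrak l\supset\mathfrak{sl}_n$.

By Burnside's theorem, the operators $\operatorname{ad}(E_jA_0)$ generate the algebra $\operatorname{End}(\mathfrak{sl}_n)$. For small $\epsilon$ the same holds for the operators $(\operatorname{Ad}M_j-1)/\epsilon$. Hence $\rho_{A_0}$ either is dense or has finite image. In the second case, Jordan's theorem gives an integer $k\ge1$, depending only on $n$, such that the $M_j^k$ commute in $\mathrm{PGL}(n,\mathbb C)$. But the commutator of $M_1^k$ and $M_2^k$ is
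$$1+(2\pi ik\epsilon)^2[E_1A_0,E_2A_0]+O(\epsilon^3),$$
which is not scalar for small $\epsilon$. ∎

### 5.2. Passing to a projective surface

By Selberg's lemma there is a normal subgroup $\pi'\subset\pi_1(S^\circ)$ of finite index such that $\rho_{A_0}(\pi')$ is torsion-free. The normalization $Y_1$ of $S$ in the corresponding cover has quotient singularities. Let $Y$ be its minimal resolution. The deck group acts on $Y$, and the exceptional curves of $Y\to Y_1$ are rational.

**Theorem 5.3.** *The variety $\mathcal R(\pi_1(Y),\mathrm{PGL}(n,\mathbb C))$ has a dense component of dimension at least $\lfloor(n-2)^2/2\rfloor$ which is not pulled back by any fibration.*

*Proof.* The local fundamental group of $S^\circ$ at a boundary point is $\mathbb Z$ or $\mathbb Z^2$. By Lemma 5.1, the restriction of $\rho_A$ to it factors through a fixed finite quotient. Representations of finite groups are rigid and $\mathcal A$ is connected, so the kernel of this restriction is independent of $A$. Taking $A=A_0$, we see that it contains the intersection of the local group with $\pi'$. Thus each $\rho_A|_{\pi'}$ factors through $\pi_1(Y)$.

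Restriction to $\pi'$ preserves density and is injective on dense representations. Since $\mathrm{GL}(n,\mathbb C)\times\mathcal A$ is irreducible, Lemma 5.2 shows that the representations $\rho_A|_{\pi'}$ lie in a single dense component of the required dimension.

Suppose that $\rho:=\rho_{A_0}$ factors on $\pi_1(Y)$ through a fibration $f:Y\to C$. If an irreducible curve in $Y$ dominates $C$, the fundamental group of its normalization has image of finite index in $\pi_1^{\rm orb}(C)$, so $\rho$ is non-trivial on it. Hence $f$ contracts all rational curves, and also the translates of its general fibres by deck transformations. In particular, the deck group acts on $C$.

The preimage of $S^\circ$ in $Y$ is affine, so every fibre of $f$ meets its complement. Thus some boundary component $D$ of $Y$ dominates $C$. It is not rational, so it lies over a boundary component of $S$. Let $\gamma$ be a loop around the latter, chosen so that the associated deck transformation $\delta$ fixes $D$ pointwise. Then $f\circ\delta=f$.

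Take a general point of $D$ as a base point. Conjugation by $\gamma$ induces $\delta_*$ on $\pi_1(Y)$, and $f_*\circ\delta_*=f_*$. Therefore $\rho(\gamma)$ centralizes $\rho(\pi')$, and so $\rho(\gamma)=1$. This contradicts Lemma 5.1. ∎

## 6. Components when the group is general

In this section $Y$ is any compact connected Kähler manifold and $G$ is any connected reductive complex Lie group. We use two standard facts, see Vinberg [Vi] and Martin [Ma]. First, $G$ has countably many conjugacy classes of reductive subgroups. Second, the morphism $\mathcal R(\pi,H)\to\mathcal R(\pi,G)$ is finite for each reductive subgroup $H$.

**Theorem 6.1.** *Let $\mathcal Z$ be an irreducible component of $\mathcal R(\pi,G)$. There are a reductive subgroup $H\subset G$, a dense component $\mathcal Z_H$ of $\mathcal R(\pi,H)$ and finite surjective morphisms*
$$\mathcal Z\longleftarrow\mathcal Z_H\longrightarrow\mathcal Z_0\times\mathcal Z_1\times\dots\times\mathcal Z_k$$
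*with the following properties. Let $\mathfrak z$ be the centre of the Lie algebra $\mathfrak h$ of $H$. Let $\mathfrak g_1,\dots,\mathfrak g_k$ represent the $\pi$-orbits of simple ideals of $\mathfrak h$, and let $Y_j\to Y$ be the étale cover given by the stabilizer $\pi_j$ of $\mathfrak g_j$.*

1. *$\mathcal Z_0$ is isomorphic to an algebraic torus of dimension $\dim H^1(\pi,\mathfrak z)$.*
2. *For $j\ge1$, $\mathcal Z_j$ is a dense component of $\mathcal R(\pi_j,\operatorname{Aut}(\mathfrak g_j))$. Either $\dim\mathcal Z_j\le N(\mathfrak g_j)$, or $\mathcal Z_j$ is the pullback of a dense component by a fibration of $Y_j$ over a hyperbolic orbicurve.*

*Moreover, $\sum_jN(\mathfrak g_j)\le2\dim G$.*

*Proof.* Every point of $\mathcal R(\pi,G)$ is given by a representation with reductive Zariski closure. By the two facts above, $\mathcal R(\pi,G)$ is a countable union of irreducible closed subsets, each of which is the image of a dense component $\mathcal Z_H$ under a finite morphism. The component $\mathcal Z$ is contained in one of them, hence it is equal to it.

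Let $\widetilde{\mathcal Z}_H\subset\operatorname{Hom}(\pi,H)$ be the corresponding irreducible component. The homomorphism $\pi\to H/H_0$ is constant on it, and after shrinking $H$ we may assume that it is surjective. It determines the action of $\pi$ on $\mathfrak z$ and on the set of simple ideals. Let $\mathfrak s_j$ be the sum of the ideals in the orbit of $\mathfrak g_j$, and set $A:=H/[H_0,H_0]$. The homomorphism
$$H\to\overline H:=A\times\operatorname{Aut}(\mathfrak s_1)\times\dots\times\operatorname{Aut}(\mathfrak s_k)$$
induces an isomorphism of Lie algebras.

The morphism $\operatorname{Hom}(\pi,H)\to\operatorname{Hom}(\pi,\overline H)$ is then finite. It is also a local homeomorphism. Indeed, given a representation close to the image of $\rho$, its values on a set of generators have unique lifts close to those of $\rho$. The relators are sent to elements of the finite kernel which are close to $1$, hence equal to $1$.

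So $\widetilde{\mathcal Z}_H$ maps onto an irreducible component. This is a product of irreducible components for the factors of $\overline H$, each containing a dense representation. Taking GIT quotients gives a finite surjective morphism $\mathcal Z_H\to\prod_j\mathcal Z_j$, and it remains to identify the factors.

The $A_0$-conjugacy classes of lifts to $A$ of the given homomorphism $\pi\to A/A_0$ form a torsor under the diagonalizable group $H^1(\pi,A_0)$, whose Lie algebra is $H^1(\pi,\mathfrak z)$. This proves (1).

Let $\gamma_1=1,\gamma_2,\dots,\gamma_l$ represent $\pi/\pi_j$. A homomorphism $\pi\to\operatorname{Aut}(\mathfrak s_j)$ inducing the given permutation of the ideals amounts to a homomorphism $\pi_j\to\operatorname{Aut}(\mathfrak g_j)$, together with isomorphisms $\mathfrak g_j\to\gamma_i\mathfrak g_j$ for $2\le i\le l$. On an irreducible component, the last $l-1$ factors of $\operatorname{Int}(\mathfrak s_j)$ act simply transitively on the choices of these isomorphisms. Thus $\mathcal Z_j$ is a dense component of $\mathcal R(\pi_j,\operatorname{Aut}(\mathfrak g_j))$, and (2) follows from Theorem 4.6 applied to $Y_j$.

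The last claim follows from $N(\mathfrak g_j)\le2\dim\mathfrak g_j$. ∎

**Corollary 6.2.** *Assume that every subgroup of finite index of the Kähler group $\pi$ has finite abelianization, as is the case if $\pi$ has property (T). Then $\dim\mathcal R(\pi,G)\le2\dim G$.*

*Proof.* The action of $\pi$ on $\mathfrak z$ factors through a finite group, so $H^1(\pi,\mathfrak z)=0$. No $Y_j$ fibres over a hyperbolic orbicurve, since such an orbicurve has a finite cover of positive genus. Now apply Theorem 6.1. ∎

**Corollary 6.3.** *Let $\mathfrak g$ be simple and let $\rho:\pi\to\operatorname{Aut}(\mathfrak g)$ be dense. If the field generated by the traces of $\rho$ has transcendence degree greater than $N(\mathfrak g)$ over $\mathbb Q$, then $\rho$ factors through a fibration of $Y$.*

*Proof.* A dense component containing $\rho$ is defined over $\overline{\mathbb Q}$, and so are the trace functions on it. Its dimension is thus at least the transcendence degree, and Theorem 4.6 applies. ∎

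## 7. Fixed points of monodromy groups

Let $\mathfrak g$ be simple and $G=\operatorname{Int}(\mathfrak g)$. Let $Y\to B$ be a holomorphic submersion of compact connected Kähler manifolds, whose fibres are connected curves of genus at least two. If $X$ is a fibre then $\pi_1(X)$ has trivial centre, so we have an exact sequence
$$1\to\pi_1(X)\to\pi_1(Y)\to\pi_1(B)\to1 .$$
As in Section 2.1, this defines an action of $\pi_1(B)$ on $\mathcal R(\pi_1(X),G)$.

**Theorem 7.1.** *Let $\mathcal F$ be an irreducible component of $\mathcal R(\pi_1(X),G)^{\pi_1(B)}$ which contains a dense representation, and assume that $\dim\mathcal F>N(\mathfrak g)$. Then there is a fibration $f:Y\to C$ onto a hyperbolic orbicurve, non-constant on every fibre of $Y\to B$, such that $\mathcal F$ is the closure of the pullback by $f|_X$ of a dense component of $\mathcal R(\pi_1^{\rm orb}(C),G)$.*

*Proof.* Apply Lemma 2.2 with trivial $\nu$. It shows that $\mathcal F$ is the closure of the restriction of a dense component of $\mathcal R(\pi_1(Y),G)$ of the same dimension. Theorem 4.6 provides $f$.

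If $f$ were constant on $X$, the image of $\pi_1(X)$ in $\pi_1^{\rm orb}(C)$ would be finite, and $\mathcal F$ would contain no dense representation. Since all the fibres are homologous, $f$ is non-constant on each of them. ∎
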